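\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sT}{\mathsf T}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ve}{\varepsilon}
\newcommand{\td}{\widetilde}
\newcommand{\Bc}{\dot B^{s_c}_{2,\infty}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Yang--Mills with small Besov norm]{Global Regularity for the
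Yang--Mills Equations with Small Critical Besov Norm in Four and More
Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth data for the Yang--Mills equations on $\R^{1+n}$,
$n\geq4$, generate global smooth solutions as soon as each dyadic
frequency block is small at the critical regularity, that is, under
smallness in $\dot B^{(n-4)/2}_{2,\infty}$. The critical Sobolev norm,
which for $n=4$ is the energy norm, may be arbitrarily large or
infinite. Covariant Strichartz estimates are first obtained with a
small loss, from unitarity and Young integration. The loss is then
removed by a decay estimate between distant time intervals.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is global regularity for the Yang--Mills
equations on Minkowski space $\R^{1+n}$ with a compact gauge group $G$.
Krieger and Sterbenz \cite{KS}, building on Rodnianski and Tao
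\cite{RT}, proved global regularity for $n\geq6$ when the initial
curvature is small in the critical Sobolev space $\dot H^{(n-4)/2}$.
Krieger and Tataru \cite{KT} reached $n=4$, using the framework of
\cite{KST}. The work of Oh and Tataru gives the small data theory for
all $n\geq4$ \cite{OT1,OT2}. For $n=4$ it also covers topologically
trivial data below twice the ground state energy \cite{OT3}. Each of
these theorems restricts the \emph{square sum} of the critical norms of
the dyadic blocks of the data. We show that, for every $n\geq4$, it is
enough to restrict their \emph{supremum}.

We first describe the equations. Give the Lie algebra $\mathfrak g$ an
invariant inner product, and give $\R^{1+n}$ the signature
$(-,+,\dots,+)$. A connection
$\mathbf D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,]$ has curvature
$F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha
+[A_\alpha,A_\beta]$, and the Yang--Mills equations are
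\begin{equation}\label{YM}
 \mathbf D^\alpha F_{\alpha\beta}=0 .
\end{equation}
We write $A=(A_1,\dots,A_n)$ and $E_j=F_{0j}$. A \emph{Coulomb data
set} is a pair $(A(0),E(0))$ with $\mathbf D_jE_j=0$ and
$\partial_jA_j=0$. The scaling
$A_\alpha\mapsto\lambda A_\alpha(\lambda t,\lambda x)$ singles out the
regularity $s_c=\frac{n-4}2$ for $(\nabla A,E)$. Recall that
$\|f\|_{\dot B^s_{2,m}}$ is the $\ell^m$ norm of the sequence
$\lambda^s\|P_\lambda f\|_{L^2}$, and that $\dot B^s_{2,2}=\dot H^s$.

\begin{thm}[Global regularity for small critical Besov norm]\label{main}
Let $n\geq4$. There is $\ve_0=\ve_0(n,G)>0$ with the following
property. Let $(A(0),E(0))$ be a Coulomb data set such that
$(\nabla A,E)(0)\in\dot H^s$ for all $s>s_c$, and
\begin{equation}\label{small}
 \|(\nabla A,E)(0)\|_{\Bc}\leq\ve_0 .
\end{equation}
Then \eqref{YM} has a unique global smooth solution with these data
such that $\partial_jA_j=0$ and
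$(\nabla A,\nabla A_0,E)\in C(\R;\Bc\cap\dot H^s)$ for all $s>s_c$.
Moreover, for all $s\geq s_c$ and $1\leq m\leq\infty$,
\begin{equation}\label{bounds}
 \sup_t\|(\nabla A,\nabla A_0,F)(t)\|_{\dot B^s_{2,m}}
 \leq C_s\|(\nabla A,E)(0)\|_{\dot B^s_{2,m}} .
\end{equation}
\end{thm}

\begin{rem}
Data which are small in the covariant critical Sobolev norm have a
Coulomb representative satisfying \eqref{small}; see
\cite[Section 5]{KS}. Thus Theorem \ref{main} contains the main theorem
of \cite{KS}. For new examples take $E(0)=0$ and let $A(0)$ be any
divergence free form made of $N$ dyadic blocks, each of critical size
$c\ve_0$. Its critical Sobolev norm is about $\ve_0\sqrt N$, and $N$ is
arbitrary. Small tails of order $|x|^{-1}$, which make that norm
infinite, are also allowed. The energy dispersion criterion of
\cite{OT1} for $n=4$ is of a different kind: it is a hypothesis on the
solution at all times, and its smallness constant depends on the energy.
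Smallness in $\ell^\infty$ Besov spaces was treated by Planchon
\cite{Pl} for power nonlinearities and by Germain \cite{Ge} for
equivariant wave maps.
\end{rem}

\begin{rem}
The space in \eqref{small} is the largest of the critical spaces
$\dot B^{s_c}_{2,m}$. For $n\geq5$ smallness cannot be dropped, because
of self-similar blowup \cite{CST,BB}. For $n=3$ global regularity needs
no smallness \cite{EM}, and we make no claim about \eqref{bounds}. We
also do not discuss the flow map on rough data.
\end{rem}

The square sum in the earlier work has a definite origin. The
interaction of a wave with the low frequencies of the connection is
removed by a direction dependent gauge transformation. This leaves a
quadratic potential, and every dyadic block contributes the square of
its size to the $L^1L^\infty$ norm of that potential. Under
\eqref{small} the best available bound on a time interval of length $T$
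is therefore $\ve_0^2\log T$.

We accept this logarithm. In the interaction picture, the primitive of
the potential has $p$-variation $O(T^{0+})$ for $p$ slightly below $2$.
Unitarity then transfers the free estimates to the covariant flow with
the same loss, and no parametrix is needed for this. To remove the loss
we show that time intervals at distance $T$ interact with strength
$T^{-c}$. There the logarithm exponentiates only to $T^{C\ve_0}$, and
dispersion beats it.

Several ingredients are borrowed. Direction dependent gauges come from
\cite{RT,KS}, and their construction as ordered products over scales
from \cite{Tao,KT}. The bilinear null structure is due to \cite{KM} and
the Strichartz estimates on cubes to \cite{KlT}. For $n=4$ we use the
second null structure of \cite{MS}, and a variant of the $L^1L^\infty$
bound for high modulations of \cite{KST}. Summing a Born series in the
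Wiener algebra is an idea of Journ\'e, Soffer and Sogge \cite{JSS}.
Young integrals in the interaction picture appear in \cite{CG}, and the
removal of a small loss by decay is modelled on restriction theory
\cite{Tao2}.

\section{Notation}

The letters $\lambda,\mu,\nu,\ell,\theta$ denote dyadic numbers. The
Littlewood--Paley multiplier $P_\lambda$ has a real even symbol
supported in $\lambda/2\leq|\xi|\leq2\lambda$, and
$f_\lambda=P_\lambda f$. Potentials and fields are understood to be the
sums of their dyadic pieces. The Leray projection is $\cP$, and
$D=-i\nabla$, $U_0(t)=e^{it|D|}$. Plane waves are
$e^{i(t\tau+x\cdot\xi)}$. In mixed norms time comes first. Given a unit
vector $\omega$, we write $\eta_\perp=\eta-(\omega\cdot\eta)\omega$.

Fix an even real bump function $\phi$, supported in $[-1,1]$ and equal
to $1$ on $[-\frac12,\frac12]$. The multiplier $Q_{<d}$ has symbol
$\phi((\tau-|\xi|)/d)$, and $Q_{\geq d}=1-Q_{<d}$. For a conjugated
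wave $\bar f$ these operators are applied before conjugation. For a
grid of frequency cubes $\cC$, we let $P_\cC$ be an adapted smooth
partition of unity, and
$\|f\|_{\ell^2L^m}^2=\sum_\cC\|P_\cC f\|^2_{L^m}$.

We fix $r$ slightly larger than $r_0=\frac{2(n-1)}{n-3}$, a small
$\delta>0$, and a large $q<\infty$. Then
\[
 c_1:=\frac nr-\frac{n-3}2\in\Big(\frac17,\frac12\Big).
\]
The dyadic constant $\mu_0$ is small and absolute. The constants
$\ve_0\ll\ve\ll1$ are chosen last, and implicit constants do not depend
on them.

\section{Analytic preliminaries}

\subsection{Functions of finite variation}
For a Banach space valued function on an interval $I$, let
$[f]_{p,I}^p=\sup\sum_j\|f(t_{j+1})-f(t_j)\|^p$ over increasing
sequences in $I$, and $\|f\|_{\sV^p}=\sup\|f\|+[f]_p$. In a Hilbert
space, $\sU^2$ is the atomic space generated by the step functions
$\sum1_{[t_j,t_{j+1})}w_j$ with $\sum\|w_j\|^2\leq1$. We use the
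following known facts, in which $1<p<2$.

\begin{itemize}
\item[(V1)] For continuous operator valued $f,g$ one has the
Young--Lo\`eve inequality
$\|\int_s^t(f-f(s))\,dg\|\lesssim_p[f]_{p,[s,t]}[g]_{p,[s,t]}$, with
the factors in either order \cite{Y,LCL}. Hence
$[\int f\,dg]_p\lesssim\|f\|_{\sV^p}[g]_p$.
\item[(V2)] For right continuous functions vanishing near $-\infty$,
$\sV^p\subset\sU^2\subset\sV^2$. For integrable $g$,
$\|\int_{-\infty}^tg\|_{\sU^2}\lesssim
\sup\{|\int\langle g,v\rangle dt|:\|v\|_{\sV^2}\leq1\}$. See
\cite[Section 2]{HHK}.
\end{itemize}

Directly from the definition,
$\|v(\cdot+h)-v\|_{L^2_t}\leq h^{1/2}[v]_2$.

\begin{lem}[Unitary flows]\label{unitary}
Let $Z$ be absolutely continuous on a compact interval, with
skew-adjoint values. Let $W'=Z'W$, with $W=1$ at the left endpoint.
Then $[W]_p\lesssim[Z]_p$. If $\td Z,\td W$ is such a pair on a second
Hilbert space and $\cJ$ is a bounded map into that space, then
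\[
 \|\cJ W^*-\td W^*\cJ\|_{\sV^p}\lesssim
 (1+[Z]_p+[\td Z]_p)^3\,[\cJ Z-\td Z\cJ]_p .
\]
\end{lem}

\begin{proof}
On any $[s,t]$, (V1) and unitarity give $[W]_p\leq[Z]_p+C[W]_p[Z]_p$.
So $\|W(t)-W(s)\|\lesssim[Z]_{p,[s,t]}$ when the right side is small.
When it is not small, the same bound holds because
$\|W(t)-W(s)\|\leq2$. Now use the superadditivity of $[Z]_p^p$. For the
second claim, apply (V1) to
$\td W^*\cJ W-\cJ=\int\td W^*\,d(\cJ Z-\td Z\cJ)\,W$ and multiply by
$W^*$.
\end{proof}

We say that a function of $t$ \emph{oscillates at rate $d$} if its
Fourier transform vanishes on $(-d/4,d/4)$.

\begin{lem}\label{osc}
Let $X$ be operator valued and oscillate at rate $d$. For any boundedly
overlapping family of intervals $I$ of length $T$,
\[
 \Big(\sum_I\big[{\textstyle\int}X\big]_{p,I}^2\Big)^{1/2}\lesssim
 (1+dT)^{\frac1p-\frac12}d^{-1/2}\|X\|_{L^2_t}.
\]
\end{lem}

\begin{proof}
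If $dT\leq1$, use the total variation. Otherwise take the primitive
$\Psi=k(d\,\cdot)*X$, with $k$ a fixed bounded, rapidly decreasing
function. It satisfies $\|\Psi\|_{L^2}\lesssim d^{-1}\|X\|_{L^2}$. Cut
$I$ into about $dT$ intervals $I'$ of length about $1/d$. Then
\[
 \alpha_{I'}:=\sup_{I'}\|\Psi\|+\|X\|_{L^1(I')}\lesssim
 d^{1/2}\|\Psi\|_{L^2(I')}+d^{-1/2}\|X\|_{L^2(I')}
\]
and $[\Psi]_{p,I}^p\lesssim\sum\alpha_{I'}^p$. Conclude by H\"older's
inequality.
\end{proof}

\subsection{Space-time norms}
For $f$ with frequencies in $\lambda/8\leq|\xi|\leq8\lambda$, put
$w(t)=U_0(-t)f(t)$ and
\begin{align*}
 \|f\|_{M_\lambda}&=\|f\|_{L^\infty L^2}+\sup_{h>0}\,
 h^{-1/2}(1+\lambda h)^{-\delta}\|w(\cdot+h)-w\|_{L^2L^2},\\
 \|f\|_{S_\lambda}&=\|f\|_{M_\lambda}+\sup_{\ell\leq\lambda}\,
 (\ell/\lambda)^\delta\,\ell^{1-\frac n2+\frac nr}\lambda^{-1/2}
 \|f\|_{L^2\ell^2L^r},
\end{align*}
where the cubes have side $\ell$. Restriction to a time interval is
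bounded in both norms, and
\begin{equation}\label{mod}
 \|Q_{\geq d}f\|_{L^2L^2}\lesssim
 d^{-1/2}(1+\lambda/d)^\delta\|f\|_{M_\lambda}.
\end{equation}
At frequency $\lambda$ the kernel of $P_\cC U_0(t)$ is
$O(\ell^n(1+\ell^2|t|/\lambda)^{-(n-1)/2})$. Since
$(n-1)(\frac12-\frac1r)>1$, the $TT^*$ argument and Young's convolution
inequality give
\begin{equation}\label{free}
 \|U_0(t)w\|_{L^2\ell^2L^r}\lesssim
 \ell^{\frac n2-\frac nr-1}\lambda^{1/2}\|w\|_{L^2}
\end{equation}
for every $r>r_0$. In particular free waves lie in $S_\lambda$.

\subsection{Null forms}
Let $\mu\lesssim1$. Consider
$\Lambda=\int_{\xi_1+\xi_2+\xi_3=0}\mathfrak m\prod_i\widehat
f_i(t,\xi_i)$, where $|\xi_1|\sim\mu$ and $|\xi_2|\sim|\xi_3|\sim1$. We
call $\mathfrak m$ a \emph{null symbol} if it is a combination of the
components of $\frac{\xi_1}{|\xi_1|}\wedge\frac{\xi_2}{|\xi_2|}$ whose
coefficients are uniformly smooth in $(\xi_1/\mu,\xi_2)$.

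\begin{lem}\label{null}
Let $\mathfrak m$ be a null symbol. Suppose that, up to conjugation,
two of the $f_i$ have $S$ norm at most $1$, and the third has $M$ norm
at most $1$ and compact support in time. Then
$|\int\Lambda\,dt|\lesssim\mu^{s_c+c_1-\delta}$.
\end{lem}

\begin{proof}
Let $\Lambda_\theta$ be the part where
$\sin\angle(\xi_1,\xi_2)\sim\theta$. For $m\geq2$ and every ordering
$i,j,k$,
\begin{equation}\label{fixedtime}
 |\Lambda_\theta|\lesssim\theta\,(\mu^n\theta^{n-1})^{1/m}
 \|f_i\|_{L^m}\|f_j\|_{L^2}\|f_k\|_{L^2}.
\end{equation}
To see this, localize $\xi_2$ to sectors of aperture $\theta$. Then
$\xi_1,\xi_3$ lie in comparable double sectors, and the localized
symbol is the Fourier transform of a function of $L^1$ norm
$O(\theta)$. Apply H\"older's inequality, then Bernstein's inequality
on $f_1$, then Cauchy--Schwarz over the sectors of $f_j,f_k$.

By Heron's formula, the product of the four numbers
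$|\xi_1|\pm|\xi_2|\pm|\xi_3|$ has modulus
$4|\xi_1\wedge\xi_2|^2\sim\mu^2\theta^2$. Two of them are $O(\mu)$ and
two are $O(1)$, so each has modulus $\gtrsim\mu\theta^2$. With
$d=c\mu\theta^2$, the time integral of $\Lambda_\theta$ therefore
vanishes when $Q_{<d}$ is applied to all three factors. Expand
$Q_{<d}=1-Q_{\geq d}$. This writes $\int\Lambda_\theta dt$ as a sum of
terms in which some factors carry $Q_{\geq d}$ and the others carry no
cutoff.

If exactly one factor carries $Q_{\geq d}$, one of the other two is
bounded in $L^2L^r$, and we take $m=r$ in \eqref{fixedtime}. Otherwise
we take $m=2$. By \eqref{mod},
\[
 \Big|\int\Lambda_\theta\,dt\Big|\lesssim
 \theta d^{-\frac12-\delta}(\mu^n\theta^{n-1})^{1/r}
 +\theta d^{-1-2\delta}(\mu^n\theta^{n-1})^{1/2}
 \lesssim\theta^{1/4}\mu^{\frac nr-\frac12-\delta}.
\]
Finally $\frac nr-\frac12=s_c+c_1$.
\end{proof}

\section{Reduction to a first order system and the main a-priori estimate}

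\subsection{Local existence}
Write $E=B+\nabla\Phi$ with $B=\cP E$, and set
\[
 u=|D|A-iB,\qquad\text{so that}\qquad
 A=\tfrac12|D|^{-1}(u+\bar u),\quad B=\tfrac i2(u-\bar u).
\]
The equations are $\partial_tA_i=E_i+\mathbf D_iA_0$,
$\mathbf D_0E_i=\mathbf D_jF_{ji}$ and $\mathbf D_jE_j=0$. In the
Coulomb gauge they give
\begin{gather}
 \Delta\Phi=-J-[A_j,\partial_j\Phi],\qquad
 \Delta A_0=J+[A_j,\partial_j(\Phi-A_0)],\label{ell}\\
 (\partial_t-i|D|)u=\cN,\label{hw}
\end{gather}
where
\begin{gather*}
 J=[A_j,B_j],\qquad
 \cQ_i=2[A_j,\partial_jA_i]-[A_j,\partial_iA_j],\\
 \cN=-i\cP\cQ-\cP\big(|D|[A_0,A]-i[A_0,B]\big)
 -i\cP\big([A_j,[A_j,A]]-[A_0,\nabla\Phi]\big).
\end{gather*}
We need the product estimate
\begin{equation}\label{prod}
 \|XY\|_{\dot B^{s_c-1}_{2,\infty}}\lesssim\|\nabla X\|_{\Bc}\|Y\|_{\Bc}.
\end{equation}
It follows from Bernstein's inequality. At output frequency $1$, with
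$\mu\lesssim1\lesssim\nu$, the interactions $X_\mu Y_{\sim1}$,
$X_{\sim1}Y_\mu$ and $X_\nu Y_{\sim\nu}$ come with the factors $\mu$,
$\mu^2$ and $\nu^{3-n}$.

\begin{prop}\label{local}
Let $s>n/2$ and $\mathcal Y^s=\Bc\cap\dot H^s$. For divergence free
$u(0)\in\mathcal Y^s$ with $\Bc$ norm below a constant independent of
$s$, the system \eqref{ell}--\eqref{hw} has a unique local solution in
$C_t\mathcal Y^s$. Its lifespan is bounded below in terms of
$\|u(0)\|_{\mathcal Y^s}$. A solution which lies in every
$C_t\mathcal Y^s$ solves \eqref{YM}.
\end{prop}

\begin{proof}
By \eqref{prod}, a Neumann series solves \eqref{ell} uniquely for
$\nabla\Phi,\nabla A_0\in\Bc$. A function whose gradient is in
$\mathcal Y^s$ is bounded, and by the usual paraproduct decomposition
it is a multiplier of $\Bc$ and of $\mathcal Y^\sigma$ for
$s_c<\sigma\leq s$. Each reinsertion in \eqref{ell} thus gains a
derivative. So the solution operator of \eqref{ell} is bounded on
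$\mathcal Y^s$, and $\cN$ is a smooth function of $u\in\mathcal Y^s$,
Lipschitz on bounded sets. Picard iteration applies.

Let $\mathcal G_\beta=\mathbf D^\alpha F_{\alpha\beta}$. The system
says that $F_{0j}=E_j$, $\mathcal G_0=0$ and $\cP\mathcal G=0$. The
identity $\mathbf D^\beta\mathcal G_\beta=0$ then gives
$\mathcal G=-\nabla\Delta^{-1}[A_j,\mathcal G_j]$. Since
$\mathcal G\in\Bc$, \eqref{prod} forces $\mathcal G=0$.
\end{proof}

\subsection{The a-priori estimate}
Take a solution on $I_0=[0,T^*]$, and let $H$ be the collection
$(\nabla A_0,\nabla\Phi,[A_i,A_j])$. Outside $I_0$ we extend $u$, and
with it $A$ and $B$, by the free flow. We extend $A_0$, $H$, $J$, $\cQ$
and $\cN$ by zero. Then \eqref{hw} holds on $\R$. Define
\begin{gather*}
 z_\lambda=\lambda^{s_c}\big(\|u_\lambda\|_{S_\lambda}
 +\|H_\lambda\|_{L^\infty L^2}+\lambda^{1/2}\|H_\lambda\|_{L^2L^2}\big),
 \qquad z^0_\lambda=\lambda^{s_c}\|u_\lambda(0)\|_{L^2},\\
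 \td z_\lambda=\sum_\mu\min\Big(\frac\mu\lambda,\frac\lambda\mu\Big)^{1/20}z_\mu,
 \qquad
 \cE_\lambda=\sum_{\nu\geq\lambda/8}\Big(\frac\lambda\nu\Big)^{1/20}\td z_\nu z_\nu .
\end{gather*}

\begin{thm}[Main a-priori estimate]\label{apriori}
If $\sup_\lambda z_\lambda\leq\ve$, then
$z_\lambda\leq Cz^0_\lambda+C\cE_\lambda$ for all $\lambda$.
\end{thm}

\begin{proof}[Proof that Theorem \ref{apriori} implies Theorem \ref{main}]
The extensions of $u$ belonging to two values of $T^*$ differ by a free
Duhamel integral. By \eqref{free}, $\sup z_\lambda$ is therefore finite
and continuous in $T^*$, and it is $O(\ve_0)$ at $T^*=0$. By
continuity, $\sup z_\lambda\lesssim\ve_0$ as long as the solution
exists.

Regard $\td z$ as given, and write the estimate as
$z\leq Cz^0+\mathcal Kz$, with $\mathcal K$ linear and positive. For a
nondecreasing weight $w$, the norm of $\mathcal K$ with respect to
$\|wz\|_{\ell^m}$ is
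$\lesssim\sup_\nu\td z_\nu\,w(8\nu)/w(\nu)$. Taking $w=1$ and
$m=\infty$ shows that $z\leq C\sum_j\mathcal K^jz^0$. Taking
$w=\lambda^k$ then gives
\begin{equation}\label{weighted}
 \|\lambda^kz_\lambda\|_{\ell^m}\lesssim_k\|\lambda^kz^0_\lambda\|_{\ell^m}
\end{equation}
for $0\leq k\leq1$.

For $k>1$, rescale so that the norm on the right is $\sim_k\ve_0$. Then
$z^0_\lambda\lesssim_k\ve_0/\lambda$, and the case $k=1$, $m=\infty$
gives $\td z_\nu\lesssim_k\nu^{-1/20}$. So $\mathcal K$ has norm at
most $\frac12$ for the weight
$w=\max(\lambda/\lambda_k,(\lambda/\lambda_k)^k)$, if $\lambda_k$ is
large in terms of $k$. Since $\|wz^0\|_{\ell^m}\lesssim_k\ve_0$, we get
\eqref{weighted} again. By Proposition \ref{local} and time reversal,
the solution is global in every $\mathcal Y^s$, and \eqref{bounds}
holds.
\end{proof}

\section{Proof of the a-priori estimate}\label{boot}

We first describe the potentials for which we prove Strichartz
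estimates. Let $\chi$ be a real bump function supported in
$\frac14\leq|\xi|\leq4$ and equal to $1$ on $\frac13\leq|\xi|\leq3$.
For a skew-Hermitian matrix function $a(t,x,\omega)$, let $\Op(a)$ be
the Weyl quantization of $\chi(\xi)a(t,x,\xi/|\xi|)$. It is
skew-adjoint. It takes frequency $\xi-\eta/2$ to $\xi+\eta/2$ with
amplitude $\chi(\xi)\widehat a(t,\eta,\xi/|\xi|)$.

\begin{defn}\label{adm}
A symbol $a$ has \emph{type} $(\mu,\theta)$ if, for each $\omega$, its
spatial Fourier support lies in
$\{|\eta|\leq2\mu,\ |\eta_\perp|\leq4\mu^{1/2}\theta\}$. We then set
\[
 |a|(t)=\mu^{n/q}\max_{j\leq n+2}\sup_\omega\theta^j
 \|\nabla_\omega^ja(t,\cdot,\omega)\|_{L^q},\qquad
 \|a\|_{\cL^m}=\big\||a|\big\|_{L^m_t}.
\]
Given $\beta>0$, a symbol is \emph{$\ve$-admissible} if it equals
$\sum_{\mu\leq\mu_0}\sum_{\theta\leq1}(b_{\mu,\theta}+v_{\mu,\theta})$,
where the pieces are skew-Hermitian, have type $(\mu,\theta)$, and
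satisfy the following with $d=2^{-10}\mu\theta^2$:
\begin{align*}
 &\widehat b_{\mu,\theta}=0\ \text{ for }|\tau-\omega\cdot\eta|<d,
 &&\|b_{\mu,\theta}\|_{\cL^2}\leq\ve\theta^\beta d^{1/2}
 &&\text{(oscillating pieces)},\\
 &\|v_{\mu,\theta}\|_{\cL^1}\leq\ve\theta^\beta,
 &&\|v_{\mu,\theta}\|_{\cL^2}\leq\ve\theta^\beta\mu^{1/2}
 &&\text{(integrable pieces)}.
\end{align*}
\end{defn}

No summability in $\mu$ is required.

\begin{thm}[Covariant Strichartz estimates]\label{linear}
Let $n\geq4$, $2\leq q<\infty$, $r>r_0$ and $\beta,\delta>0$. Let $a$
be $\ve$-admissible with $\ve$ sufficiently small, and let $U(t,s)$ be
the unitary propagator generated by $i|D|+\Op(a)$. For $w$ with
frequencies in $\frac18\leq|\xi|\leq8$,
\[
 \|U(t,0)w(t)\|_{S_1}\lesssim\|w\|_{\sU^2},\qquad
 \|U(t,0)w(t)\|_{M_1}\lesssim\|w\|_{\sV^2}.
\]
\end{thm}

\begin{prop}[Structure of the connection]\label{structure}
There is $\beta=\beta(n)>0$ such that the following holds when $r-r_0$,
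$\delta$ and $1/q$ are small. If $\sup z_\lambda\leq\ve$, then
\[
 \ad P_{\leq\mu_0}(\omega\cdot A-A_0)=a+a',
\]
where $a$ is $C\ve$-admissible and
$\|\Op(a')f\|_{L^1L^2}\lesssim\ve\|f\|_{L^2L^\infty}$.
\end{prop}

These two results are proved in Sections \ref{sec:structure}--\ref{sec:disp}.
We now deduce Theorem \ref{apriori} from them. By scaling we take
$\lambda=1$.

\subsection*{$\bullet$ Products}
By a \emph{field} $Y$ we mean an order zero multiplier applied to $u$
or $\bar u$ (a \emph{wave}) or to $H$ (an \emph{elliptic} field). A
\emph{potential} $X$ is $|D|^{-1}$ applied to a field. On $I_0$, both
$\cN$ and $|D|H$ are sums of order zero multipliers applied to products
$XY$. By Bernstein's inequality,
\[
 \|Y_\nu\|_{L^\infty L^m}\lesssim\nu^{2-\frac nm}z_\nu\quad(m\geq2),
 \qquad
 \|Y_\nu\|_{L^2L^m}\lesssim\nu^{\frac32-\frac nm}z_\nu\quad(m\geq r).
\]
For elliptic fields the second bound holds for all $m\geq2$. Below,
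$\mu\lesssim1\lesssim\nu$, and we record only the factor multiplying
the two $z$'s.

To estimate $P_1(XY)$ in $L^2L^2$, put a low frequency factor in
$L^2L^\infty$, which gives at most $\mu^{1/2}$. Put two high frequency
factors in $L^2L^r\cdot L^\infty L^2$, which gives
$\nu^{4-n-c_1}$. Rescaling, we find
\begin{equation}\label{L2L2}
 \|P_\lambda(XY)\|_{L^2L^2}\lesssim\lambda^{\frac{5-n}2}\cE_\lambda .
\end{equation}
Together with the proof of \eqref{prod}, this bounds the contribution
of $H$ to $z_1$ by $\cE_1$.

Products with an elliptic factor are better. At output frequency $1$
they obey the following bounds in $L^1L^2$:
\begin{equation}\label{L1L2}
\begin{array}{llll}
 X_\mu Y_{\sim1},&Y\text{ elliptic}:&L^2L^\infty\cdot L^2L^2,&\mu^{1/2},\\
 X_{\sim1}Y_\mu,&X\text{ elliptic}:&L^2L^2\cdot L^2L^\infty,&\mu^{3/2},\\
 X_{\sim1}Y_\mu,&Y\text{ elliptic}:&L^2L^r\cdot L^2L^{2r/(r-2)},&\mu^{c_1},\\
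 X_\nu Y_{\sim\nu},&\text{either elliptic}:&L^2L^r\cdot L^2L^2,&
 \nu^{2-\frac n2-\frac nr}.
\end{array}
\end{equation}
The only interaction in $\cN$ with an elliptic factor that is missing
from this list is $P_\mu A_0$ times a wave of frequency $\sim1$.

\subsection*{$\bullet$ The paradifferential equation}
Put $\mathcal R=P_1\cN-\Op(a+a')u_1$. On $I_0$ we have
\[
 (\partial_t-i|D|-\Op(a))u_1=\mathcal R+\Op(a')u_1 .
\]
Apply Theorem \ref{linear} and (V2) on $I_0$, and \eqref{free} outside
$I_0$. This gives
\[
 \|u_1\|_{S_1}\lesssim z_1^0+\ve\|u_1\|_{S_1}
 +\sup\Big|\int\langle\mathcal R,\td u\rangle\,dt\Big|,
\]
where $\td u$ is supported in $I_0$ and $\|\td u\|_{M_1}\leq1$. We
absorb the middle term. It remains to bound the supremum by $\cE_1$.

\subsection*{$\bullet$ Terms with an elliptic factor}
For $\mu\leq\mu_0$, consider the contribution of $P_\mu A_0$ to
$-P_1\cP(|D|[A_0,A]-i[A_0,B])$. Its symbol agrees with that of
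$-\Op(\ad P_\mu A_0)u_1$ when the frequency $\eta$ of $A_0$ is zero. So
the difference is an integrable superposition of translates of
$\nabla P_\mu A_0$ times waves of frequency $\sim1$. It is covered by
the third line of \eqref{L1L2}, and so is the range
$\mu_0<\mu\lesssim1$. All other terms with an elliptic factor are
listed in \eqref{L1L2}.

\subsection*{$\bullet$ The null forms}
Move $\cP$ onto $\td u$, so that all three factors in
$\langle\cQ,\cP P_1\td u\rangle$ are divergence free. Label the
frequencies so that $\xi_1$ is the smallest, and rescale as in Lemma
\ref{null}. Each term contains a contraction
$\xi_k\cdot\widehat f_l(\xi_l)$ with $k\neq l$. In it we may replace
$\xi_k$ by $\cP(\xi_l)\xi_k$, which is linear in
$\xi_1\wedge\xi_2$ and has size $|\xi_1\wedge\xi_2|/|\xi_l|$.
Expressing $A$ through $u$ divides by both input frequencies. We
therefore obtain a null symbol, unless $l=1$ and $\xi_1$ is an input
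frequency much smaller than the others. For null symbols, Lemma
\ref{null} gains the power $c_1-\delta>\frac1{20}$ of the frequency
ratio, so the total is $O(\cE_1)$.

The exceptional terms of $P_1\cN$ are
\[
 P_1\cP\big[P_\mu A_j,\,D_j|D|^{-1}(u+\bar u)\big],\qquad\mu\leq\mu_0 .
\]
From the part containing $u$ we subtract
$\Op(\ad(\omega\cdot P_\mu A))u_1$. Let $\eta,\zeta$ be the input
frequencies and $p_1$ the symbol of $P_1$. Since
$\eta\cdot\widehat A=0$, the difference has symbol
\[
 \ad(\zeta\cdot\widehat{P_\mu A})\Big(
 \frac{(p_1\cP)(\zeta+\eta)}{|\zeta|}
 -\frac{\chi(\zeta+\eta/2)(p_1\cP)(\zeta)}{|\zeta+\eta/2|}\Big).
\]
The bracket is smooth and vanishes at $\eta=0$. So Lemma \ref{null}
applies here too.

\subsection*{$\bullet$ The conjugate wave}
It remains to pair $[P_\mu A_j,D_j|D|^{-1}\bar u]$ with
$\cP P_1\td u$. Let $d$ be a small absolute constant. The pairing
vanishes if $Q_{<d}$ is applied to all of $u_\mu$, $u_{\sim1}$ and
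$\td u$, because the two large time frequencies then have the same
sign. If $u_{\sim1}$ or $\td u$ carries $Q_{\geq d}$, use \eqref{mod}
and $\|P_\mu A\|_{L^2L^\infty}\lesssim\mu^{1/2}z_\mu$. In the remaining
case, $Q_{<d}u_{\sim1}$ lies in $L^2L^r$, and \eqref{hw} and
\eqref{L2L2} give
\[
 \mu^{-1}\|Q_{\geq d}u_\mu\|_{L^2L^{2r/(r-2)}}\lesssim
 \mu^{\frac nr-1}\|\cN_\mu\|_{L^2L^2}\lesssim\mu^{c_1}\cE_\mu .
\]
Since $\sum_{\mu\leq1}\mu^{c_1}\cE_\mu\lesssim\td z_1$, this completes
the proof of Theorem \ref{apriori}.\qed

\section{Decomposing the connection}\label{sec:structure}

We prove Proposition \ref{structure}. From Section \ref{boot} we use
only the product estimates. In this section $0\pm$ denotes exponents
which tend to zero with $r-r_0$, $\delta$ and $1/q$. We omit $\ad$ from
the notation.

Fix $\mu\leq\mu_0$ and rescale this frequency to $1$. The bounds in
Definition \ref{adm} are invariant under this rescaling, and the
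transversal support condition becomes
$|\eta_\perp|\leq4\mu^{-1/2}\theta$. Let $\Pi^\omega_\theta$ be a
dyadic partition of unity whose symbols are real functions of
$|\eta_\perp|/|\eta|$, supported in $[\theta/2,2\theta]$. With
$d=2^{-10}\theta^2$, put
\[
 b_\theta=\Pi^\omega_\theta\,\omega\cdot|D|^{-1}\re Q_{<d}u_1,\qquad
 v_\theta=\Pi^\omega_\theta\big(\omega\cdot|D|^{-1}\re Q_{\geq d}u_1-P_1A_0\big).
\]
These sum to $P_1(\omega\cdot A-A_0)$. On their supports
$|\eta|-|\omega\cdot\eta|\geq\theta^2/16$, so $b_\theta$ satisfies the
support condition of an oscillating piece.

The kernel of $\Pi^\omega_\theta P_1U_0(s)$ has $L^1$ norm
$\lesssim(1+\theta^2|s|)^{n+1}$, and so do its derivatives under
$\theta\nabla_\omega$. For bounded, rapidly decreasing $k_0,k_1$,
\begin{equation}\label{kernels}
\begin{split}
 Q_{<d}u&=\int d\,k_0(d\cdot s)\,U_0(s)u(t-s)\,ds,\\
 Q_{\geq d}u&=\int k_1(d\cdot s)\,U_0(s)\cN(t-s)\,ds .
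\end{split}
\end{equation}
Contraction with $\omega$ gains a factor $\theta$, because
$\omega\cdot\widehat u=\cP(\eta)\omega\cdot\widehat u$. Bernstein's
inequality from $L^r$ now gives
\[
 \|b_\theta\|_{\cL^2}\lesssim\ve\theta^{\frac32-},\qquad
 \|v_\theta\|_{\cL^2}\lesssim\ve\theta^{\frac12-}.
\]
So $b_\theta$ is an oscillating piece, and only the $\cL^1$ norm of
$v_\theta$ is in question.

Let $\td\Pi^\omega$ be a smooth cutoff to the double tube
$\{|\eta|\sim1,\ |\eta_\perp|\lesssim\theta\}$, and set
\[
 \|F\|_*=\int\sup_\omega\|\td\Pi^\omega F(t)\|_{L^q}\,dt .
\]
A term $F$ of $\Delta A_0$ contributes $O(\|F\|_*)$ to
$\|v_\theta\|_{\cL^1}$. By \eqref{kernels}, a term $F$ of $\cN$
contributes $O(\theta^{-1}\|F\|_*)$. This improves by a factor
$\theta^2/d_1$ if $\td\Pi^\omega F$ is supported where
$|\tau-|\eta||\geq d_1\gg\theta^2$. We may split $F$ in an $\omega$
dependent way, since this is done after the $\omega$ derivatives have
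been taken.

\subsection{Dimensions $n\geq5$}
Let $\frac1m=\frac1r+\frac1{2n+1}$. Every product satisfies
$\|P_{\sim1}(XY)\|_{L^1L^m}\lesssim\ve^2$. Indeed, a low frequency
factor gains a positive power of its frequency in $L^2L^{2n+1}$. Two
factors of frequency $\nu\gtrsim1$ in $L^2L^r$ give
$\nu^{5-n-2c_1}$. Hence
$\|v_\theta\|_{\cL^1}\lesssim\ve^2\theta^{-1+(n-1)(1/m-1/q)}
\leq\ve^2\theta^{1/4}$, and we take $a'=0$.

\subsection{Dimension $n=4$}
Here $r=6+$. For every field $Y$ and cubes of side $\ell\leq\lambda$,
\begin{equation}\label{cubes}
 \|Y_\lambda\|_{L^2\ell^2L^r}\lesssim
 \ve\,\ell^{1-4/r}\lambda^{1/2}(\lambda/\ell)^\delta .
\end{equation}
We also have
\begin{equation}\label{43}
 \|P_\nu(XY)\|_{L^{4/3}L^\infty}\lesssim\ve^2\nu^{9/4}.
\end{equation}
To check this, take $\nu=1$. For low-high interactions use
$L^2L^\infty\cdot L^4L^\infty$. For two factors of frequency
$\lambda\gg1$, decompose into opposite unit cubes and use
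$L^2\ell^2L^\infty\cdot L^4\ell^2L^\infty$. This gives
$\lambda^{-1}\lambda^{\frac12+}\lambda^{\frac14+}$, which is summable.

Finally, a field $g$ of frequency $\sim1$ lies in $L^4L^{3+}$ by
interpolation. So Bernstein's inequality on the tube gives
\begin{equation}\label{43use}
 \|Xg\|_*\lesssim\ve\theta^{1-}\|X\|_{L^{4/3}L^\infty}.
\end{equation}

\subsection*{$\bullet$ Terms with an elliptic factor}
The terms in \eqref{L1L2} satisfy
$\|F\|_*\lesssim\ve^2\theta^{\frac32-}$. The remaining ones are
$F=(P_\nu A_0)g$ with $\nu\lesssim1$. Their $L^1L^2$ norm is
$O(\ve^2\nu^{-1})$. Combining this with \eqref{43} and \eqref{43use},
\[
 \sum_\nu\|(P_\nu A_0)g\|_*\lesssim\ve^2\sum_\nu
 \min\big(\nu^{1/4}\theta^{1-},\,\nu^{-1}\theta^{\frac32-}\big)
 \lesssim\ve^2\theta^{\frac{11}{10}-}.
\]
All these terms are acceptable.

\subsection*{$\bullet$ Two waves: a gain in the angle}
Let $\cQ^\nu,J^\nu$ be the parts of $\cQ,J$ in which the smaller input
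frequency is $\nu$. Let $v^\nu_\theta$ be their contribution to
$v_\theta$. Put $\lambda=\max(\nu,1)$ and $\ell=\min(\nu,1)$. We write
$\lessapprox$ for an inequality up to a factor
$C\ve^2(\lambda/\theta)^{0+}$. We claim that, for an absolute $c>0$,
\begin{equation}\label{anglegain}
 \|v^\nu_\theta\|_{\cL^1}\lessapprox(\nu/\theta)^{1/2}\quad(\nu\leq\theta),
 \qquad
 \|v^\nu_\theta\|_{\cL^1}\lessapprox\theta^c\quad(\nu\geq\theta^{3/2}).
\end{equation}

Each term is at worst $\nu^{-1}fg$, where $f,g$ are waves of
frequencies $\nu$ and $\sim\lambda$. We put the cutoff to $I_0$ on $g$.
If $\nu\leq\theta$, then $g$ may be restricted to a tube of width
$O(\theta)$, and
\[
 \|fg\|_*\lesssim\|f\|_{L^2L^\infty}\,\theta^{\frac3m-}\|g\|_{L^2L^m}.
\]
If $\nu>\theta$, decompose both factors into cubes of side $\ell$. For
$\nu\geq1$ only nearly opposite cubes interact. For $\nu<1$ there are
$O(1)$ cubes of $f$, and $O(1/\ell)$ cubes of $g$ contribute for each
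$\omega$. Each output lies in $O(1)$ boxes of volume $\ell\theta^3$.
Hence, for $m_1,m_2\in\{2,r\}$,
\[
 \|fg\|_*\lesssim\theta^{0-}\ell^{-1/2}
 (\ell\theta^3)^{\frac1{m_1}+\frac1{m_2}}
 \|f\|_{L^2\ell^2L^{m_1}}\|g\|_{L^2\ell^2L^{m_2}} .
\]
With all exponents equal to $r$, \eqref{cubes} yields
\begin{equation}\label{borderline}
 \|\nu^{-1}fg\|_*\lessapprox\min\big((\nu\theta)^{1/2},\theta\big).
\end{equation}
This settles $J^\nu$, the first half of \eqref{anglegain}, and the case
$\theta\sim1$. If $g$ carries $Q_{\geq d_1}$ with $d_1\geq\theta^2$, we
may use the exponent $2$ and \eqref{mod} instead. This multiplies the
bound \eqref{borderline} by $\theta(\lambda d_1)^{-1/2}$. For
$\nu>\theta$ the same applies to $f$, with the factor
$\theta(\nu d_1)^{-1/2}$.

For $\cQ^\nu$ with $\nu\geq\theta^{3/2}$ we must improve
\eqref{borderline} by a power of $\theta$. Let $\vartheta=\theta^c$.
Split $f$ smoothly according to whether its frequency is within angle
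$\vartheta$ of $\pm\omega$.

In the first part, all three frequencies are within angle
$O(\vartheta)$ of $\pm\omega$. Write the contraction used in Section
\ref{boot} as
\[
 \cP(\xi_l)\xi_k=(\omega\cdot\xi_k)\cP(\xi_l)\omega+\cP(\xi_l)(\xi_k)_\perp .
\]
On these sectors, $\cP(\xi_l)\omega$ and $(\xi_k)_\perp/|\xi_k|$ are
multipliers whose kernels have $L^1$ norm $O(\vartheta)$. So we gain
$\vartheta$.

In the second part, the wedge product of any two of the frequencies has
size $\gtrsim\nu\vartheta$. By Heron's formula, every signed sum of the
three lengths has modulus $\gtrsim\ell\vartheta^2$. Let $d_1$ be a
small multiple of $\ell\vartheta^2$, so that
$d_1\gtrsim\theta^{3/2}\vartheta^2$, and write
\[
 fg=(Q_{\geq d_1}f)g+(Q_{<d_1}f)(Q_{\geq d_1}g)+(Q_{<d_1}f)(Q_{<d_1}g).
\]
On a cube of side $\ell$, or on a tube of width $O(\theta)$, the cutoff
$Q_{<d_1}$ costs at most $\vartheta^{-C}$. Up to such factors, the
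gains are as follows.
\begin{itemize}
\item The third term has output modulation at least $d_1$. It gains
$\theta^2/d_1$, hence $\theta^{1/2}$.
\item The second term gains $\theta d_1^{-1/2}$, hence $\theta^{1/4}$.
\item If $\nu\geq\theta^{1/2}$, the first term gains
$\theta(\nu d_1)^{-1/2}$, hence $\theta^{1/2}$.
\item If $\nu<\theta^{1/2}$, then \eqref{kernels} and \eqref{43} give
$\nu^{-1}\|Q_{\geq d_1}f\|_{L^{4/3}L^\infty}\lesssim
\ve\vartheta^{-C}\nu^{1/4}$. By \eqref{43use}, the first term gains
$\theta^{1/8}$.
\end{itemize}
The total is $\vartheta+\vartheta^{-C}\theta^{1/8}$, which proves
\eqref{anglegain} for small $c$.

\subsection*{$\bullet$ Two waves: a gain in the frequency}
Let $K$ be a large absolute constant, fixed before $r,\delta,q$. By
\eqref{anglegain}, the sum of the $v^\nu_\theta$ over
$\nu\leq(2/\theta)^K$ has $\cL^1$ norm $O(\ve^2\theta^{c/2})$. From now
on $\nu>(2/\theta)^K$. The proof of \eqref{L2L2} gives, for $j\leq n+2$,
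\begin{equation}\label{crude}
 \|\nabla_\omega^jv^\nu_\theta\|_{L^2_tL^\infty_\omega L^2_x}
 \lesssim\ve^2\theta^{-C}\nu^{-1/7}\leq\ve^2\theta\nu^{-1/8}.
\end{equation}
So what remains of $v_\theta$ after removing these $v^\nu_\theta$ is an
integrable piece.

We put the terms with $\nu>\mu^{-20}$ into $a'$. Undoing the scaling
multiplies \eqref{crude} by $\mu^{-3/2}$, so their sum has norm
$O(\ve^2\mu)$. The kernel formula \eqref{weyl} below then gives the
stated bound for $\Op(a')$.

For $\nu\leq\mu^{-20}$, take the dyadic
$\sigma\in[\nu^{-1/40},2\nu^{-1/40})$. Then
$\mu^{1/2}\leq\sigma\ll\theta^2$, and we regard $v^\nu_\theta$ as a
symbol of angular type $\sigma$. Let $\sT$ be the multiplier with
symbol $\phi((\tau-\omega\cdot\eta)/\sigma)$. By \eqref{crude}, both
$\sT v^\nu_\theta$ and $(1-\sT)v^\nu_\theta$ have $\cL^2$ norm
$O(\ve^2\theta\sigma^5)$. The latter is thus an oscillating piece. Each
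$\sigma$ comes from $O(1)$ values of $\nu$. So the proposition follows
once we show
\begin{equation}\label{second}
 \|\sT v^\nu_\theta\|_{\cL^1}\lessapprox\theta^{-C}\sigma^{1/7},
\end{equation}
since for large $K$ this is $O(\ve^2\theta\sigma^{1/8})$.

On the support of $\sT\Pi^\omega_\theta P_1$ we have
$|\tau\pm|\eta||>d$. By \eqref{ell} and \eqref{hw}, the Fourier
transform of $\sT v^\nu_\theta$ is therefore the symbol of
$\sT\Pi^\omega_\theta P_1$ times
\begin{equation}\label{formula}
 \frac{\cP(\eta)\omega\cdot\widehat{\cQ^\nu}}{|\eta|^2-\tau^2}
 +\frac{\widehat{J^\nu}}{|\eta|^2}.
\end{equation}
Use $(\tau-\omega\cdot\eta,\eta)$ as variables. One sees that these
multipliers, and their derivatives under $\sigma\nabla_\omega$, have
kernels with $L^1_x$ norm
$\lesssim\theta^{-C}\sigma(1+\sigma|t|)^{-2}$, uniformly in $\omega$.

Decompose the inputs into nearly opposite unit cubes. By
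\eqref{cubes}, the $L^1L^{r/2}$ norms of the products
$\nu^{-1}P_\cC f\,P_{\cC'}g$ have sum $\lessapprox1$. If an input
carries $Q_{\geq\sigma}$, then \eqref{mod} gains
$(\nu\sigma)^{-1/2}\leq\sigma$. Also, $Q_{<\sigma}P_\cC$ is bounded on
$L^2L^r$, since $\sigma\geq1/\nu$. So we may assume that both inputs
carry $Q_{<\sigma}$. Products of two $u$'s or of two $\bar u$'s then
have $|\tau|\sim\nu$, and are annihilated by $\sT$.

In a mixed product, both pieces of $u$ have direction
$\omega'+O(1/\nu)$ for some unit vector $\omega'$, and
$\tau=\omega'\cdot\eta+O(\sigma)$. After $\sT$ is applied, we thus have
$|(\omega-\omega')\cdot\eta|\lesssim\sigma$. If
$|\omega-\omega'|\geq\sigma^{1/2}$, this confines $\eta$ to a slab of
thickness $O(\sigma^{1/2})$. Bernstein's inequality from $L^{r/2}$ to
$L^q$ then gains $\sigma^{1/7}$.

If $|\omega-\omega'|<\sigma^{1/2}$, the two terms of \eqref{formula}
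cancel. The term $2[A_j,\partial_jA_i]=2\partial_j[A_j,A_i]$ gains
$1/\nu$. For each piece of $u$ or $\bar u$ we have
$\partial_iA=\omega'_iB$, up to a multiplier of size $1/\nu$. So
$\cQ^\nu$ may be replaced by $-\omega'J^\nu$, and \eqref{formula}
becomes $\widehat{J^\nu}$ times
\[
 \frac1{|\eta|^2}-\frac{\cP(\eta)\omega\cdot\omega'}{|\eta|^2-\tau^2}.
\]
This vanishes identically when $\omega'=\omega$ and
$\tau=\omega\cdot\eta$, because
$\cP(\eta)\omega\cdot\omega=|\eta_\perp|^2/|\eta|^2$. The kernel bounds
therefore improve by $\theta^{-C}\sigma^{1/2}$. This proves
\eqref{second}, and with it Proposition \ref{structure}.\qed

\section{Reduction to a dispersive estimate}

The rest of the paper proves Theorem \ref{linear}. From now on $1<p<2$,
and $0+$ denotes exponents which tend to zero as $p\to2$. For an
operator $X(t)$ we write $X^\sharp(t)=U_0(-t)X(t)U_0(t)$.

Let $a$ have type $(\mu,\theta)$, and let $K(x,y)$ be the inverse
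Fourier transform of $\chi a$ in $\xi$. For $m\in\{q,\infty\}$,
\begin{equation}\label{weyl}
\begin{gathered}
 \Op(a)f(x)=\int K(x-\tfrac y2,y)f(x-y)\,dy,\\
 \mu^{n/m}\|K(\cdot,y)\|_{L^m}\lesssim
 \theta^{-n-2}\langle y\rangle^{-n-2}|a|(t).
\end{gathered}
\end{equation}
On $L^2$ there is no loss in $\theta$, that is,
$\|\Op(a)\|\lesssim|a|(t)$. To see this, cut the symbol into sectors of
aperture $\theta$. For each part,
$\int\sup_x|K(x,y)|\,dy\lesssim|a|(t)$. Since
$|\eta_\perp|\lesssim\theta$, each part has its input and output in a
slightly larger sector. So the parts are almost orthogonal.

Next, on the support of such a symbol,
\[
 |\xi+\tfrac\eta2|-|\xi-\tfrac\eta2|
 =\omega\cdot\eta+O(|\eta||\eta_\perp|^2)
 =\omega\cdot\eta+O(\mu^2\theta^2).
\]
As $\mu_0$ is small, $\Op(b_{\mu,\theta})^\sharp$ has no time
frequencies in $[-d/2,d/2]$.

Now let $a$ be admissible, let $Z'=\Op(a)^\sharp$, and let
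$W(t)=U_0(-t)U(t,0)$, so that $W'=Z'W$. Consider boundedly overlapping
intervals of length $T\geq1$. The pieces with $\mu<T^{-2}$ have total
$L^2_t$ norm $O(T^{-1})$, so they contribute $O(T^{-1/2})$ to the
square sum of the variations. For each of the other $O(1+\log T)$
values of $\mu$, use Lemma \ref{osc} on the oscillating pieces and the
total variation on the integrable ones. With Lemma \ref{unitary} this
gives
\begin{equation}\label{var}
 \Big(\sum_I[W]_{p,I}^2\Big)^{1/2}\lesssim
 \Big(\sum_I[Z]_{p,I}^2\Big)^{1/2}\lesssim T^{0+}.
\end{equation}
The pieces with $\theta<\theta_0$ contribute only
$\theta_0^\beta T^{0+}$.

It follows that
$\|W(\cdot+h)-W\|_{L^2_t}\lesssim h^{1/2}(1+h)^\delta$ in operator
norm; for $h\leq1$ we use $Z'\in L^2_t$. This proves the $M_1$ estimate
of Theorem \ref{linear}.

By (V2) and \eqref{free}, for an operator valued $Y$ with values of
frequency $\sim1$ and any $r>r_0$,
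\begin{equation}\label{transfer}
 \|U_0(t)Y(t)w\|_{L^2(I)\ell^2L^r}\lesssim
 \ell^{\frac n2-\frac nr-1}\|Y\|_{\sV^p(I)}\|w\| .
\end{equation}
So $U$ obeys \eqref{free} on intervals of length $T$, with a loss
$T^{0+}$. The next proposition removes this loss. Let $\td P$ be a
smooth cutoff to $|\xi|\sim1$ which equals $1$ on
$\frac18\leq|\xi|\leq8$. It commutes with $U$.

\begin{prop}[Decay between distant intervals]\label{decay}
There is $c>0$ such that the following holds for small $\ve$. Let
$|I|=T\geq1$, and let $I_1<I_2$ be subintervals of $I$ at distance at
least $T/4$. Then
\[
 \Big|\int_{I_2}\int_{I_1}\langle U(t,s)\td Pf(s),\td Pg(t)\rangle
 \,ds\,dt\Big|\lesssim T^{-c}\|f\|_{L^2L^1}\|g\|_{L^2L^1}.
\]
\end{prop}

\begin{proof}[Proof that Proposition \ref{decay} implies Theorem \ref{linear}]
By the atomic structure of $\sU^2$, it remains to prove the
$L^2\ell^2L^r$ bound for constant $w$. Interpolate Proposition
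\ref{decay} with \eqref{transfer} for an exponent in $(r_0,r)$. The
same form is then $O(T^{-c'})$ on $L^2L^{r'}\times L^2L^{r'}$, for some
$c'>0$.

We use the $TT^*$ argument. Decompose the $(s,t)$ plane into squares of
side $T_0$ along the diagonal and Whitney squares of dyadic sides
$T\geq T_0$. For each side length, the projections of the squares have
bounded overlap. There are $O(\ell^{-n})$ cubes. So the square of the
operator norm in question is
\[
 \lesssim T_0^{0+}\ell^{\,n-\frac{2n}r-2}+\ell^{-n}T_0^{-c'} .
\]
Take $T_0\sim\ell^{-2n/c'}$, and then take $p$ so close to $2$ that
$T_0^{0+}\lesssim\ell^{-2\delta}$.
\end{proof}

\section{Proof of the dispersive estimate}\label{sec:disp}

We may assume that $T$ is large and that $\beta\leq\frac12$. By
Bernstein's inequality we may also assume $q>4n/\beta$. For a small
$\kappa>0$ put
\[
 \theta_0=T^{-\kappa},\qquad\rho=\theta_0^{n+3},\qquad\mu_1=\rho^{n+2}.
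\]
Constants $C$ in exponents depend only on $n$, $q$, $\beta$ and the
size of the matrices. We call $X(t)$ \emph{negligible} if
$[\int X^\sharp]_{p,I}\lesssim T^{0+}T^{-\beta\kappa}$. The pieces of
$a$ with $\theta<\theta_0$ or $\mu<T^{-2}$ have a negligible sum. There
remain $O(\log^2T)$ pieces. We call them \emph{high} if $\mu>\mu_1$,
and \emph{low} otherwise.

\subsection{The high pieces}
Let $a_*$ be a high piece. Split its kernel in \eqref{weyl} according
to whether $|K(x,y)|$ is below or above
$T^{-\kappa}|a_*|(t)\langle y\rangle^{-n-2}$. Compose both parts with
$\td P$ on either side. This writes $\Op(a_*)=X^0+X^1$, where both
terms are skew-adjoint, and
\begin{equation}\label{split}
 \|X^0\|_{L^2\to L^2}\lesssim T^{-\kappa}|a_*|(t),\qquad
 \|X^1\|_{L^2\to L^1}\lesssim T^{C\kappa}|a_*|(t).
\end{equation}
The second bound holds because Chebyshev's inequality places the large
part of $K(\cdot,y)$ in $L^2$.

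If $a_*$ is oscillating, we also apply the time multiplier
$1-\phi(2\tau/d)$ to both $(X^i)^\sharp$. This does not change their
sum. It preserves the $L^2_t$ versions of \eqref{split}, since
$d\geq T^{-C\kappa}$ and
$\|\td PU_0(s)\|_{L^1\to L^1}\lesssim\langle s\rangle^{n+1}$. In both
cases $X^0$ is negligible, by Lemma \ref{osc} or by its $L^1_t$ bound.

Let $\cB$ be the sum of the $X^1$. Then
$[\int\cB^\sharp]_{p,I}\lesssim T^{0+}$. Divide the space between $I_1$
and $I_2$ into about $T^\kappa$ equal intervals. By superadditivity, on
one of them, $I_*$, the variation is $\lesssim T^{0+}T^{-\kappa/2}$. At
a negligible cost we redefine $\cB=0$ on $I_*$. With
$N=L^2L^1+L^1L^1$, we have
\begin{equation}\label{Bbound}
 \|\cB w\|_N\lesssim T^{C\kappa}\|w\|_{L^\infty L^2}.
\end{equation}

\subsection{Freezing the direction in the low pieces}
Cover the support of $\td P$ by $O(\rho^{-n})$ cubes $\cC$ of side
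$\rho$, with centers $\xi_\cC$ and directions $\omega_\cC$. Choose
adapted real bump functions $p_\cC$, supported in $2\cC$, with
$\sum p_\cC^2\leq1$ and with equality on the support of $\td P$. Define
\[
 \cJ f=(p_\cC(D)f)_\cC\in\textstyle\bigoplus_\cC L^2 .
\]
Let $h_\cC$ be $|\xi|-\omega_\cC\cdot\xi$ times an adapted cutoff which
equals $1$ on $10\cC$. The factor $|\xi|-\omega_\cC\cdot\xi$ vanishes
to second order at $\xi_\cC$. So
$\int|y||\check h_\cC(y)|\,dy\lesssim\rho$, and hence
\begin{equation}\label{hcomm}
 |\nabla h_\cC|\lesssim\rho,\qquad
 \|[h_\cC(D),\psi]\|\lesssim\rho\|\nabla\psi\|_{L^\infty}.
\end{equation}
On the summand indexed by $\cC$, we take the free flow to be
$e^{it\Lambda_\cC(D)}$, where
$\Lambda_\cC=\omega_\cC\cdot\xi+h_\cC$, and we define $X^\sharp$
accordingly. Since $\Lambda_\cC=|\xi|$ on $10\cC$, the map $\cJ$
intertwines the free flows.

For a low piece $a_*$, let
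$a_*^\cC=\chi(\xi_\cC)a_*(t,x,\omega_\cC)$, viewed as a multiplication
operator. Then
\begin{equation}\label{freeze}
 \big\|\cJ\Op(a_*)-(\textstyle\bigoplus a_*^\cC)\cJ\big\|
 \lesssim\rho\,\theta_0^{-n-2}|a_*|(t)=T^{-\kappa}|a_*|(t).
\end{equation}
This follows from \eqref{weyl} in three steps. Replacing $x-y/2$ by $x$
has relative error $\mu_1|y|$. Commuting $K(x,y)$ with all the
$p_\cC(D)$ has relative error $\rho^{-n}\mu_1/\rho=\rho$. Replacing
$e^{-iy\cdot D}p_\cC(D)$ by $e^{-iy\cdot\xi_\cC}p_\cC(D)$ has relative
error $\rho|y|$, by Plancherel's theorem.

If $a_*$ is oscillating, then $(a_*^\cC)^\sharp$ oscillates at rate
$d$, by \eqref{hcomm} and $\rho\mu\ll d$. Let $a^\cC$ be the sum of the
frozen low pieces. By Lemma \ref{osc}, the primitive of
$(\bigoplus a^\cC)^\sharp$ has variation $O(T^{0+})$, and the errors
\eqref{freeze} have a negligible sum.

\subsection{The gauge transformation}
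Fix $\cC$ and drop it from the notation. All fixed time bounds below
have majorants which do not depend on $\cC$. Let
$L=\partial_t-\omega_\cC\cdot\nabla$. For a frozen oscillating piece we
solve $L\psi_{\mu,\theta}=b_{\mu,\theta}$ by convolving along the flow
of $L$ with $k(d\,\cdot)$, as in Lemma \ref{osc}. The kernel $k$ is
real, so $\psi_{\mu,\theta}$ is skew-Hermitian.

We sort the low pieces into $O(\log T)$ levels. Let $b_k$ and $\psi_k$
be the sums over $d=2^k$. Let $v_k$ be the sum of the integrable pieces
with $\mu=2^k$, and put $a_{\leq k}=\sum_{j\leq k}(b_j+v_j)$. With
$\gamma=\beta/4>n/q$, define
\[
 \|F\|_{k,m}=2^{kn/m}\Big(\|F\|_{L^m}
 +\sup_y(2^k|y|)^{-\gamma}\|F(\cdot+y)-F\|_{L^m}\Big).
\]
Then $\|FF'\|_{k,m}\lesssim\|F\|_{k,m}\|F'\|_{k,\infty}$. For an
oscillating piece the difference quotient costs
$(\mu/d)^\gamma\sim\theta^{-2\gamma}$, which $\theta^\beta$ absorbs.
Thus
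\begin{equation}\label{levels}
\begin{gathered}
 \big\|\|\psi_k\|_{k,q}\big\|_{L^2_t}\lesssim\ve2^{-k/2},\qquad
 \big\|\|\psi_k\|_{k,\infty}\big\|_{L^\infty_t}\lesssim\ve,\\
 \big\|\|a_{\leq k}\|_{k,\infty}+\|b_k\|_{k,\infty}\big\|_{L^2_t}
 \lesssim\ve2^{k/2},\qquad
 \big\|\|v_k\|_{k,q}\big\|_{L^1_t}\lesssim\ve .
\end{gathered}
\end{equation}
Starting from the identity below the lowest level, put
$O_k=e^{\psi_k}O_{k-1}$. Let $O$ be the last of these. The factors are
unitary, so their H\"older seminorms add. Hence
$\|O_k^{\pm1}\|_{k,\infty}\lesssim1$.

Let $V=O^{-1}(a^\cC O-LO)$. Telescoping the expression
$O_k^{-1}(a_{\leq k}O_k-LO_k)$ gives $V=\sum V_k$, where
$V_k=O_{k-1}^{-1}R_kO_{k-1}$ and
\[
 R_k=v_k+(\Ad e^{-\psi_k}-1)a_{\leq k}
 -\int_0^1(\Ad e^{-s\psi_k}-1)b_k\,ds .
\]
By \eqref{levels} and Cauchy--Schwarz in time,
\begin{equation}\label{log}
 \sum_k\int\|V_k(t)\|_{k,q}\,dt\leq C\ve\log T .
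\end{equation}
Let $U_V$ be the propagator generated by $i\Lambda_\cC(D)+V$, and set
\[
 U_\cC(t,s)=O(t)U_V(t,s)O(s)^{-1}.
\]
With the derivation $\fd X=-i[h_\cC(D),X]$, the generator of $U_\cC$ is
$i\Lambda_\cC(D)+a^\cC+(\fd O)O^{-1}$.

We claim that $\bigoplus(\fd O)O^{-1}$ is negligible. Put
$\Gamma_k=(\fd O_k)O_k^{-1}$. Then
\[
 \Gamma_k=\int_0^1\Ad(e^{s\psi_k})\fd\psi_k\,ds+\Ad(e^{\psi_k})\Gamma_{k-1}.
\]
By unitarity,
\[
 \|\Gamma_k-\Gamma_{k-1}-\fd\psi_k\|\lesssim
 \|\psi_k\|_{L^\infty}\sum_{j\leq k}\|\fd\psi_j\| .
\]
By \eqref{hcomm},
$\|\fd\psi_j\|_{L^2_t}\lesssim\rho\theta_0^{-2}2^{j/2}$. So
$(\fd O)O^{-1}-\sum_j\fd\psi_j$ has $L^1_t$ norm
$O(\rho\theta_0^{-2}\log T)$. Each $(\fd\psi_j)^\sharp$ oscillates at
rate $2^j$, and Lemma \ref{osc} proves the claim.

\subsection{The Born series}

\begin{lem}\label{born}
There is $\alpha=\alpha(n,q,\beta)>0$ such that the following holds for
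small $\kappa$ and $\ve$. If $f,g$ are supported in $I$, with $f$
before $I_*$ and $g$ after it, then
\[
 \Big|\iint\langle U_\cC(t,s)p_\cC(D)f(s),p_\cC(D)g(t)\rangle\,ds\,dt\Big|
 \lesssim T^{-\alpha}\|f\|_N\|g\|_N .
\]
\end{lem}

\begin{proof}
Normalize $\|f\|_N=\|g\|_N=1$. Each spatial derivative of $O$ or $V$
costs $O(\mu_1\log T)$, which is smaller than $\rho^2$ by a power of
$T$. So we may truncate $O^{-1}$ and $V$ to frequencies
$\lesssim\rho^2$, with an error $O(T^{-10})$. We absorb the truncated
$O^{-1}p_\cC(D)$ into $f$ and $g$. It then suffices to estimate
$\iint\langle U_V(t,s)f,g\rangle$, where $f,g$ are bounded in $N$ and
have frequencies in $3\cC$.

Next we split the potential. Suppose $\|F\|_{0,q}\leq1$, and put
\[
 F^{(j)}=P_{\leq\nu}(F1_{|F|>2^{-j}}),\qquad\nu^{\gamma-n/q}\sim2^j .
\]
Then $\|F-F^{(j)}\|_{L^\infty}\lesssim2^{-j}$. By Plancherel's theorem
and Chebyshev's inequality,
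$\|\widehat{F^{(j)}}\|_{L^1}\lesssim\nu^{n/2}2^{j(q/2-1)}$. Both norms
are dilation invariant. Apply this to each rescaled $V_k(t)$, telescope
in $j$, and truncate in frequency. By \eqref{log}, the truncated $V$
equals $\sum_{j\geq0}V^j$, where
\[
 \|V^j(t)\|_{L^\infty}\leq2^{-j}y(t),\qquad
 \|\widehat{V^j}(t)\|_{L^1}\leq2^{C_0j}y(t),\qquad
 \int y\leq C\ve\log T,
\]
and each $V^j$ has frequencies $O(\rho^2)$.

Expand $U_V(t,s)$ in its Born series. A term is indexed by $m\geq0$ and
$\mathbf j=(j_1,\dots,j_m)$. It is an integral over
$s<t_1<\dots<t_m<t$ of free flows interlaced with the $V^{j_i}(t_i)$.
Write $|\mathbf j|=\sum j_i$ and $Y_m=(C\ve\log T)^m/m!$. We estimate
each term in two ways.

First fix $t_1,\dots,t_m$, and integrate over $s<t_1$ and $t>t_m$ using
the dual free Strichartz estimates. This bounds the term by a constant
times $2^{-|\mathbf j|}Y_m$. So the terms with $m>\log T$ or
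$2^{|\mathbf j|}>T^{4\alpha}$ have sum
$\lesssim(T^{-1}+T^{-2\alpha})T^{C\ve}$.

For the other terms, write each $V^{j_i}(t_i)$ as a superposition of
constant matrices times $e^{ix\cdot\eta_i}$. Put $t_0=s$, $t_{m+1}=t$
and $\zeta_i=\eta_1+\dots+\eta_i$. Then
$|\zeta_i|\lesssim\rho^2\log T\ll\rho$, so all frequencies stay in the
region where $\Lambda_\cC=|\xi|$. Apart from the matrices, the
resulting operator is
\[
 e^{ix\cdot\zeta_m}e^{i(t-s)\Theta(D)},\qquad
 \Theta(\xi)=\sum_{i=0}^m\frac{t_{i+1}-t_i}{t-s}\,|\xi+\zeta_i| .
\]
This is a convex combination. On a fixed ball about $\xi_\cC$, it
therefore differs from $|\xi|$ by $O(\rho)$ in every $C^k$ norm,
uniformly in $m$. Its Hessian in the $n-1$ variables orthogonal to
$\omega_\cC$ is thus uniformly positive definite. By stationary phase,
the operator maps $L^1$ to $L^\infty$ on these frequencies with norm
$\lesssim|t-s|^{-(n-1)/2}\lesssim T^{-\frac32(1-\kappa)}$. Also,
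$f$ and $g$ have $L^1L^1$ norm $O(T^{1/2})$. So these terms have sum
\[
 \lesssim T^{1-\frac32(1-\kappa)}
 \sum_m\sum_{2^{|\mathbf j|}\leq T^{4\alpha}}2^{C_0|\mathbf j|}Y_m
 \lesssim T^{-\frac12+\frac32\kappa+4\alpha(C_0+1)+C\ve}.
\]
Take $\alpha=1/(20(C_0+1))$.
\end{proof}

\subsection{Completion of the proof}
Normalize $f$ and $g$ in $L^2L^1$, and extend them by zero outside
$I_1$ and $I_2$. Let $\td U$ be the unitary propagator on
$\bigoplus_\cC L^2$ whose generator is that of $\bigoplus U_\cC$ plus
$\cJ\cB\cJ^*$. Let $\td Z$ be the primitive of its potential part in
the interaction picture. Note that $\cB\cJ^*\cJ=\cB$. The constructions
above therefore give
\[
 [\td Z]_{p,I}\lesssim T^{0+},\qquad
 [\cJ Z-\td Z\cJ]_{p,I}\lesssim T^{0+}T^{-\beta\kappa}.
\]
The map $\cJ$ is isometric on the range of $\td P$. By Lemma
\ref{unitary} and the dual of \eqref{transfer}, the form in Proposition
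\ref{decay} equals
$\langle w_-(t_*),w_+(t_*)\rangle+O(T^{0+}T^{-\beta\kappa})$. Here
$t_*\in I_*$ and
\[
 w_-(t)=\int_{s<t}\td U(t,s)\cJ\td Pf(s)\,ds,\qquad
 w_+(t)=\int_{s>t}\td U(t,s)\cJ\td Pg(s)\,ds .
\]
The same estimates give $\sup_I\|w_\pm\|\lesssim T^{0+}$. By Duhamel's
formula on $I$,
\begin{align*}
 w_-(t_*)&=\int_{s<t_*}{\textstyle\bigoplus}U_\cC(t_*,s)\,
 \cJ\big(\td Pf+\cB\cJ^*w_-\big)(s)\,ds,\\
 w_+(t_*)&=\int_{s>t_*}{\textstyle\bigoplus}U_\cC(t_*,s)\,
 \cJ\big(\td Pg-\cB\cJ^*w_+\big)(s)\,ds .
\end{align*}
Both sources vanish on $I_*$. By \eqref{Bbound}, both have $N$ norm
$O(T^{C\kappa})$. Apply Lemma \ref{born} to each of the
$O(T^{C\kappa})$ cubes. The form is then
\[
 \lesssim T^{C\kappa-\alpha}+T^{0+}T^{-\beta\kappa}.
\]
Since $\alpha$ does not depend on $\kappa$, we may first choose
$\kappa$ small and then $p$ close to $2$. This proves Proposition
\ref{decay}, and with it Theorems \ref{linear} and \ref{main}.\qed

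\end{document}
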